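\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\title{A sharp higher-order Cheeger inequality for directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ret}{ret}
\DeclareMathOperator{\cir}{cir}
\DeclareMathOperator{\cp}{cap}
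\DeclareMathOperator{\TV}{TV}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda_k^*(G)$ be the $k$th reweighted eigenvalue of a weighted
directed graph $G$. Define the return conductance of a vertex set as the
least weight of arcs whose deletion prevents every walk from leaving the
set and coming back, divided by the volume of the set. Let $\rho_k(G)$
be the least number such that some $k$ disjoint nonempty sets all have
return conductance at most $\rho_k(G)$. For $k\ge2$ we prove
\[
       \lambda_k^*(G)/2\le\rho_k(G)\le C\sqrt{\lambda_k^*(G)\,k\log k},
\]
and we show that $k\log k$ has the optimal order. This answers the
question of Lau, Tung, and Wang of finding a higher-order Cheeger
inequality for directed graphs. The case $k=2$ removes the logarithmic
loss from their Cheeger inequality for directed edge conductance.
The argument also applies to vertex capacities, where it gives the
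optimal Cheeger inequality for directed vertex expansion. To reach
exactly $k$ sets, we adapt Li's method of selecting sets at one
threshold while restricting the spectral embedding.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $G=(V,E,w)$ be a finite loopless directed graph with positive arc
weights and no isolated vertices. Write $\mu(v)$ for the total weight of
the arcs entering or leaving $v$, and put $\mu(S)=\sum_{v\in S}\mu(v)$
and $S^c=V\setminus S$. A \emph{circulation} is a function $A$ on $E$
with $0\le A\le w$ whose inflow equals its outflow at every vertex. Let
$\lambda_1(A)\le\lambda_2(A)\le\cdots$ be the eigenvalues associated with
the Rayleigh quotient
\begin{equation}\label{eq:rayleigh}
        \frac{\frac12\sum_{uv\in E}A_{uv}(f(u)-f(v))^2}{\sum_v\mu(v)f(v)^2}.
\end{equation}
The $k$th \emph{reweighted eigenvalue} of $G$ is
$\lambda_k^*(G)=\max_A\lambda_k(A)$.

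An \emph{excursion} from $S$ is a directed walk that begins and ends in
$S$ and visits a vertex outside $S$. Let $\ret(S)$ be the least weight
of a set of arcs that meets every excursion from $S$. We define the
\emph{return conductance} and its $k$-way version by
\begin{equation}\label{eq:rho}
 \rho(S)=\frac{\ret(S)}{\mu(S)},\qquad
 \rho_k(G)=\min_{\substack{S_1,\ldots,S_k\\ \text{disjoint, nonempty}}}
                 \ \max_{1\le i\le k}\rho(S_i).
\end{equation}
Thus $\rho_k(G)=0$ exactly when $G$ has at least $k$ strongly connected
components. If $G$ is Eulerian, and in particular if it is undirected,
then $\ret(S)$ is the weight $w(S,S^c)$ of the arcs leaving $S$.
For every $G$, the number $\rho_2(G)$ is within a factor of two of the
directed edge conductance
\begin{equation}\label{eq:phi}
 \varphi(G)=\min_{\varnothing\ne X\subsetneq V}
                    \frac{w(X,X^c)}{\min\{\mu(X),\mu(X^c)\}}.
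\end{equation}
The last two facts are checked in Section~\ref{sec:preliminaries}.

For undirected graphs, higher-order Cheeger inequalities are due to Lee,
Oveis Gharan, and Trevisan~\cite{LOT} and to Louis, Raghavendra, Tetali,
and Vempala~\cite{LRTV}. Li~\cite{Li} recently found the optimal form:
there are $k$ disjoint sets of conductance $O(\sqrt{\lambda_k\log k})$.
That paper reports that Lau obtained the same bound independently.

Lau, Tung, and Wang~\cite{LTW} introduced reweighted eigenvalues of
directed graphs and proved
\begin{equation}\label{eq:ltw}
 \Omega(\lambda_2^*(G))\le\varphi(G)
       \le O\Bigl(\sqrt{\lambda_2^*(G)\log(1/\varphi(G))}\Bigr).
\end{equation}
They also showed that the direct analogue of the higher-order inequality
is false. The difficulty is that a strongly connected component can have
both a large incoming and a large outgoing boundary. They left open how
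to formulate and prove a higher-order inequality for directed graphs,
and whether the logarithm in \eqref{eq:ltw} is needed. We settle both
questions.

\begin{theorem}\label{thm:main}
For an absolute constant $C$, every weighted directed graph $G$ as above
and every integer $2\le k\le|V|$ satisfy
\begin{equation}\label{eq:main}
       \frac{\lambda_k^*(G)}2\le\rho_k(G)\le C\sqrt{\lambda_k^*(G)\,k\log k}.
\end{equation}
\end{theorem}

Neither the factor $k$ nor the logarithm can be reduced. For every
$k\ge2$, Section~\ref{sec:sharpness} constructs a graph with
$\rho_k(G)=\Omega(1)$ and $\lambda_k^*(G)=O(1/(k\log k))$. The optimal
constant is therefore larger than in the undirected case by a factor of
order $\sqrt k$.

We call the setting above the \emph{arc model}. The same proof covers the
\emph{vertex model} of~\cite{LTW}. There $\mu$ is an arbitrary positive
weight on $V$, the arcs have no weights, and a circulation may carry at
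most $\mu(v)$ through each vertex $v$. The number $\ret(S)$ is now the
least weight of a set of vertices that meets every excursion from $S$.
With these changes, define $\lambda_k^*$ and $\rho_k$ by
\eqref{eq:rayleigh} and \eqref{eq:rho}. Throughout, $\Delta\ge2$ is an
upper bound on the number of arcs at a vertex.

\begin{theorem}\label{thm:vertex}
In the vertex model, every integer $2\le k\le|V|$ satisfies
\[
 \frac{\lambda_k^*(G)}4\le\rho_k(G)
                 \le C\sqrt{\lambda_k^*(G)\,k\log k\,\log\Delta}.
\]
\end{theorem}

For undirected graphs, Kwok, Lau, and Tung~\cite{KLT} bound the $k$-way
vertex expansion by $O(k^{9/2}\log k)\sqrt{\lambda_k^*\log\Delta}$.
Theorem~\ref{thm:vertex} replaces $k^{9/2}\log k$ by $\sqrt{k\log k}$;
see the end of Section~\ref{sec:selection}. We do not claim that the
joint dependence on $k$ and $\Delta$ is optimal.

We state the two-set case separately, in the usual terms. Let
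$\partial^+X$ be the set of out-neighbors of $X$ in $X^c$. The directed
vertex expansion $\psi(G)$ is obtained by replacing the numerator of
\eqref{eq:phi} with $\mu(\partial^+X)$.

\begin{theorem}\label{thm:two}
In the arc model, $\varphi(G)\le C\sqrt{\lambda_2^*(G)}$. In the vertex
model, $\psi(G)\le C\sqrt{\lambda_2^*(G)\log\Delta}$.
\end{theorem}

The vertex bound of~\cite{LTW} has $\log(\Delta/\psi(G))$ in place of
$\log\Delta$, and the authors ask whether the extra term is necessary.
The remaining factor $\log\Delta$ is needed even for undirected
graphs~\cite{KLT}.

\subsection{Proof overview}

Duality turns a bound on $\lambda_k^*$ into a vector-valued map $F$ on $V$
that has small energy for all circulations at once. We round such maps to
sets in several rounds.

\paragraph{From energy to variation.}
The logarithm in \eqref{eq:ltw} is lost when $F$ is projected to a line,
since the circulation may be chosen after the projection. We never
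estimate the energy of a projection. Instead we bound the variation of
the rounded function by Cauchy--Schwarz, with all the randomness in a
factor that the capacities alone control. This proves
Theorem~\ref{thm:two}. It also turns an embedding of total mass $\ell$
into at least $2\ell/3$ disjointly supported functions of small variation.

\paragraph{One constraint or two sets.}
The passage to exactly $k$ sets rests on the main idea of~\cite{Li}. All
sets are improved at one threshold $\tau$, and later embeddings are
restricted so that they have little mass on earlier sets. Each improved
set either splits into two good sets or is well connected internally. In
the second case, a single linear constraint keeps the embedding away from
it. Consequently each round either completes the family or reduces the
number of missing sets by a third. Reducing this deficit geometrically
goes back to Lau's argument described in~\cite[Section~1]{Li}.

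\paragraph{What changes for directed graphs.}
Two tools of~\cite{Li} must be replaced. There is no fixed eigenspace to
project, because each circulation has its own, so we solve a new minimax
problem in every round. Also, a set of small return conductance may have
a large boundary, so its boundary arcs cannot be paid for directly.
We trim the earlier sets until the new embedding is uniformly small on
what remains. The total amount trimmed stays bounded because the deficit
decreases geometrically.

Section~\ref{sec:preliminaries} contains the duality arguments, and
Section~\ref{sec:variation} proves the variation estimate.
Sections~\ref{sec:cut} and~\ref{sec:geometry} supply the operations of a
single round. Section~\ref{sec:selection} assembles them.

\section{Notation and preliminaries}\label{sec:preliminaries}

Until Section~\ref{sec:sharpness} we treat the two models together.
Put $\kappa=1$ in the arc model and $\kappa=\log\Delta$ in the vertex
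model. The letter $C$ denotes a positive absolute constant that may change
from line to line. Means and medians on a vertex set are taken with
respect to $\mu$. For an arc $e=uv$, write $\nabla_ef=f(u)-f(v)$.

\paragraph{Capacities and circulations.}
For $E'\subseteq E$, let $\cp(E')$ be the weight of $E'$ in the arc model.
In the vertex model, let it be the least weight of a vertex set containing
an endpoint of each arc of $E'$. In both models $\cp$ is monotone and
subadditive, and every circulation satisfies $A(E')\le2\cp(E')$.
Moreover, $\ret(S)$ is the least capacity of an arc set meeting all
excursions from $S$. We write $\cp(X,Y)$ and $A(X,Y)$ when $E'$ consists
of the arcs from $X$ to $Y$. In the vertex model, define $\varphi(G)$ by
\eqref{eq:phi} with numerator $\cp(X,X^c)$.

Since $A(S,S^c)=A(S^c,S)$, we may put
\[
                 \cir(S)=\max_AA(S,S^c)=\max_AA(S^c,S).
\]
Let $X\subseteq S$. An arc leaving $X$ either leaves $S$ or goes to
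$S\setminus X$. An arc entering $S\setminus X$ either enters $S$ or comes
from $X$. Hence
\begin{align}
 \max\{\cir(X),\cir(S\setminus X)\}&\le\cir(S)+2\cp(X,S\setminus X),
                                                   \label{eq:local-global}\\
 \cir(S\setminus X)&\le\cir(S)+\cir(X).            \label{eq:difference}
\end{align}

\begin{lemma}\label{lem:easy}
In both models,
\[
 \cir(S)\le2\ret(S),\qquad \lambda_k^*(G)\le4\rho_k(G),\qquad
 \rho_2(G)\le\varphi(G)\le2\rho_2(G).
\]
In the arc model, $\cir(S)\le\ret(S)$ and $\lambda_k^*(G)\le2\rho_k(G)$.
\end{lemma}

\begin{proof}
Let $E'$ meet every excursion from $S$, with $\cp(E')=\ret(S)$. Decompose a
circulation $A$ into directed cycles. On each cycle, the exits from $S$
begin arc-disjoint excursions, and each of these contains an arc of $E'$.
Thus $A(S,S^c)\le A(E')$, which gives the bounds on $\cir(S)$.

If $f=\sum_ic_i\one_{S_i}$ for disjoint sets $S_i$, then
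$(\nabla_ef)^2\le2\sum_ic_i^2(\nabla_e\one_{S_i})^2$. The quotient
\eqref{eq:rayleigh} is therefore at most $2\max_i\cir(S_i)/\mu(S_i)$, and
the min-max principle gives the bounds on $\lambda_k^*$.

The arcs from $X$ to $X^c$ meet all excursions from $X$ and all excursions
from $X^c$, so $\rho_2\le\varphi$. Conversely, let $S$ be the lighter of
two disjoint nonempty sets, and choose $E'$ as above. Let $Q$ consist of
the vertices outside $S$ that can be reached from $S$ without using $E'$,
and let $P=V\setminus(S\cup Q)$. All arcs leaving $S\cup Q$, and all arcs
leaving $Q$, lie in $E'$. Therefore
\begin{equation}\label{eq:order}
             \cp(S\cup Q,P)\le\ret(S),\qquad \cp(Q,P\cup S)\le\ret(S).
\end{equation}
One of $P,Q$ has weight at least $\mu(S)/2$, so one of these two cuts
shows that $\varphi(G)\le2\rho(S)$.
\end{proof}

For an Eulerian graph in the arc model, $w$ is itself a circulation.
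Then $w(S,S^c)\le\cir(S)\le\ret(S)\le w(S,S^c)$, as claimed in the
introduction.

\paragraph{Energy, variation, and potentials.}
For $S\subseteq V$, a map $F:S\to\R^q$, and a function $h:S\to\R$, define
\[
 \En_S(F)=\max_A\sum_eA_e\norm{\nabla_eF}^2,\qquad
 \TV_S(h)=\max_A\sum_eA_e|\nabla_eh|.
\]
Both maxima run over circulations supported on arcs inside $S$. We omit
the subscript when $S=V$. Note that $\TV(\one_S)=2\cir(S)$. Circulations
inside disjoint sets can be added, so
\begin{equation}\label{eq:superadditive}
       \sum_i\En_{S_i}(F)\le\En(F)\qquad\text{if the sets $S_i$ are disjoint.}
\end{equation}
For $p:S\to\R$, put
$D_S(p)=\int_\R\cp(\{p>t\},\{p\le t\})\,dt$, with level sets taken in $S$.
The use of the two functions $r\pm h$ below comes from~\cite{LTW}.

\begin{lemma}[Potentials]\label{lem:potential}
For every $h:S\to\R$ there is $r:S\to\R$ such that $D_S(r+h)$ and
$D_S(r-h)$ are both at most $\TV_S(h)$.
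\end{lemma}

\begin{proof}
All arcs in this proof lie inside $S$, and $p$ denotes either of $r\pm h$.
In the arc model, linear programming duality gives $r$ with
\[
             \TV_S(h)=\sum_ew_e\max\{0,|\nabla_eh|+\nabla_er\}.
\]
This is at least $\sum_ew_e\max\{0,\nabla_ep\}=D_S(p)$.

In the vertex model, write the capacity constraints as
$\sum_{e\ni v}A_e\le2\mu(v)$. Duality gives $r$ and $y\ge0$ with
\[
 \TV_S(h)=2\sum_{v\in S}\mu(v)y(v),\qquad
 y(u)+y(v)\ge|\nabla_eh|+\nabla_er\ge\nabla_ep\quad(e=uv).
\]
If $p(u)>t\ge p(v)$, then $u$ or $v$ belongs to
$Z_t=\{x\in S:|p(x)-t|\le y(x)\}$. Thus
$D_S(p)\le\int\mu(Z_t)\,dt=\TV_S(h)$.
\end{proof}

\begin{lemma}[Threshold rounding]\label{lem:rounding}
The support of every nonzero function $h\ge0$ on $V$ contains a nonempty
set $T$ with $\rho(T)\le\TV(h)/\sum_v\mu(v)h(v)$.
\end{lemma}

\begin{proof}
Take $r$ from Lemma~\ref{lem:potential}. Put $X_t=\{r+h>t\}$,
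$Q_t=\{r-h>t\}$, and $T_t=X_t\setminus Q_t\subseteq\supp h$. Delete the
arcs leaving $X_t$ and the arcs leaving $Q_t$. A walk that now leaves
$T_t$ enters $Q_t$ and stays there. Hence
$\int\ret(T_t)\,dt\le2\TV(h)$, whereas
$\int\mu(T_t)\,dt=2\sum_v\mu(v)h(v)$. Some nonempty $T_t$ has the
required ratio.
\end{proof}

\paragraph{Embeddings with prescribed constraints.}
The next lemma is a constrained form of the duality for eigenvalue sums
in~\cite{KLT}.

\begin{lemma}\label{lem:embedding}
Let $S_1,\ldots,S_p$ be nonempty vertex sets, where $0\le p<k$, and put
$\ell=k-p$. For some $q$ there is a map $F:V\to\R^q$, with mean zero on
each $S_i$, such that
\begin{equation}\label{eq:isotropy}
 \sum_v\mu(v)F(v)F(v)^T\preceq I,\qquad \sum_v\mu(v)\norm{F(v)}^2=\ell,
\end{equation}
and $\En(F)\le2\ell\lambda_k^*(G)$.
\end{lemma}

\begin{proof}
Let $W\subseteq L^2(\mu)$ be the space of functions with mean zero on each
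$S_i$, and let $\Pi$ be its orthogonal projector. Let $\mathcal Y$ be the
compact convex set of self-adjoint operators with $0\preceq Y\preceq\Pi$
and $\tr Y=\ell$. Write $L_A$ for the self-adjoint operator with Rayleigh
quotient \eqref{eq:rayleigh}. The span of its first $k$ eigenfunctions
meets $W$ in dimension at least $\ell$. Projecting onto an
$\ell$-dimensional subspace of this intersection shows that
$\min_{Y\in\mathcal Y}\tr(L_AY)\le\ell\lambda_k^*$.

The trace is bilinear in $(A,Y)$. By the minimax theorem, one
$Y\in\mathcal Y$ satisfies this bound for all $A$. Let $f_a$ be an
orthonormal eigenbasis of $Y$, with eigenvalues $y_a\in[0,1]$, and set
$F(v)=(\sqrt{y_a}f_a(v))_a$. Its coordinates lie in $W$. The matrix in
\eqref{eq:isotropy} is $\operatorname{diag}(y_a)$, and
$\sum_eA_e\norm{\nabla_eF}^2=2\tr(L_AY)$.
\end{proof}

\section{From energy to variation}\label{sec:variation}

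Given numbers $z_e\ge0$ on the arcs, define
\begin{equation}\label{eq:load}
 R_v=\frac1{\mu(v)}\sum_{e\ni v}w_ez_e^2\quad\text{(arc model)},\qquad
 R_v=\max_{e\ni v}z_e^2\quad\text{(vertex model)},
\end{equation}
where an empty maximum is zero. For a random variable $z$, write
$\norm z_p=(\Ex|z|^p)^{1/p}$. We call $z$ \emph{subgaussian} if
$\norm z_p\le C\sqrt p$ for all $p\ge2$.

\begin{lemma}\label{lem:variation}
Let $F:S\to\R^q$, $h:S\to\R$, and $b:S\to[0,\infty)$. Suppose that
\[
                 |\nabla_eh|\le z_e\,(b(u)+b(v))\,\norm{\nabla_eF}
\]
for every arc $e=uv$ inside $S$. Then
\begin{equation}\label{eq:variation}
                 \TV_S(h)^2\le4\En_S(F)\sum_{v\in S}\mu(v)b(v)^2R_v.
\end{equation}
If the $z_e$ are subgaussian, with any joint distribution, then
$\norm{R_v}_2\le C\kappa$.
\end{lemma}

\begin{proof}
For a circulation $A$ inside $S$, Cauchy--Schwarz gives
\[
 \Bigl(\sum_eA_e|\nabla_eh|\Bigr)^2
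 \le\Bigl(\sum_eA_e\norm{\nabla_eF}^2\Bigr)
       \cdot2\sum_{v\in S}b(v)^2\sum_{e\ni v}A_ez_e^2.
\]
In both models the innermost sum is at most $2\mu(v)R_v$, whatever $A$ is.
This proves \eqref{eq:variation}. In the arc model, Minkowski's inequality
gives $\norm{R_v}_2\le\max_e\norm{z_e}_4^2\le C$. In the vertex model, take
$p=4+\log\Delta$. Then
$\norm{R_v}_2\le\norm{\max_{e\ni v}z_e}_p^2\le C\Delta^{2/p}p\le C\kappa$.
\end{proof}

\begin{definition}
For $\tau>0$, a nonempty set $S$ is a \emph{$\tau$-expander} if
\[
       \cp(X,S\setminus X)\ge\tau\min\{\mu(X),\mu(S\setminus X)\}
                              \qquad\text{for every }X\subseteq S.
\]
The weights $\mu$ are those of the whole graph.
\end{definition}

Let $p$ be a function on a $\tau$-expander $S$, with median $m$.
Integrating the definition over the level sets of $p$ gives
\begin{equation}\label{eq:median}
                   \tau\sum_{v\in S}\mu(v)|p(v)-m|\le D_S(p).
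\end{equation}

\begin{lemma}[Mass on an expander]\label{lem:poincare}
If $S$ is a $\tau$-expander and $F:S\to\R^q$ has mean zero, then
\[
              \sum_{v\in S}\mu(v)\norm{F(v)}^2\le\frac{C\kappa}{\tau^2}\En_S(F).
\]
\end{lemma}

\begin{proof}
Let $M$ denote the left side. All vertex sums in this proof run over $S$.
Let $g$ be a standard Gaussian vector in $\R^q$. Put $f=\ip gF$, let $c$ be
the smallest median of $f$, and put $h=(f-c)|f-c|$.

Take $r$ from Lemma~\ref{lem:potential}, and let $m_\pm$ be medians of
$r\pm h$. Since $f$ has mean zero and $0$ is a median of $h$,
\eqref{eq:median} gives
\begin{align*}
 2\sum\mu f^2\le2\sum\mu|h|&\le\sum\mu\,|2h-(m_+-m_-)|\\
   &\le\sum\mu\,|r+h-m_+|+\sum\mu\,|r-h-m_-|\le\frac2\tau\TV_S(h).
\end{align*}
Taking expectations, we obtain $\tau M\le\Ex\TV_S(h)$.

For an arc inside $S$ with $\nabla_eF\ne0$, put
$z_e=|\nabla_ef|/\norm{\nabla_eF}$. This is the absolute value of a standard
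Gaussian variable. Put $z_e=0$ for all other arcs. Then
Lemma~\ref{lem:variation} applies with $b=|f-c|$. We have
$\norm{f(v)^2}_2=\sqrt3\norm{F(v)}^2$. Also,
$c^2\mu(S)\le2\sum\mu f^2$ because $c$ is a median, so
$\norm{c^2}_2\le2\sqrt3M/\mu(S)$. Therefore
\[
 \Ex\sum_v\mu(v)b(v)^2R_v
   \le2\sum_v\mu(v)\bigl(\norm{f(v)^2}_2+\norm{c^2}_2\bigr)\norm{R_v}_2
   \le C\kappa M.
\]
Now \eqref{eq:variation} gives $\tau^2M^2\le C\kappa M\En_S(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Lemma~\ref{lem:embedding}, with $k=2$ and $S_1=V$, gives a map of mean
zero, total mass one, and energy at most $2\lambda_2^*$. If
$\varphi(G)>0$, then $V$ is a $\varphi(G)$-expander. Thus
Lemma~\ref{lem:poincare} shows that $\varphi(G)^2\le C\kappa\lambda_2^*$
in both models.

It remains to check that $\psi(G)\le2\varphi(G)$ in the vertex model.
Taking the heavier side of any cut shows that $\psi(G)\le1$, so assume
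$\varphi(G)\le1/2$. Let $X$ attain $\varphi(G)$, and let $Z$ be a lightest
vertex set covering the arcs that leave $X$. Then
$\partial^+(X\setminus Z)\subseteq Z$ and $\mu(X\setminus Z)\ge\mu(X)/2$,
while the complement of $X\setminus Z$ contains $X^c$. This set gives the
required bound.
\end{proof}

\section{Cut improvement and trimming}\label{sec:cut}

The first lemma plays the role of the minimization in
\cite[Section~3]{Li} and of the count truncated at two in
\cite[Section~6]{Li}. The alternative between a balanced cut and a large
expander is also familiar from expander decompositions; see~\cite{BPS}
for the directed case.

\begin{lemma}[Cut improvement]\label{lem:cut}
Let $\tau>0$, and let $T$ be a nonempty set with $\cir(T)\le\tau\mu(T)$.
At least one of the following holds.
\begin{enumerate}
\item[(a)] $T$ contains a $\tau$-expander $S$ with $\cir(S)\le5\tau\mu(S)$.
\item[(b)] $T$ contains two disjoint nonempty sets $S$, each satisfying
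           $\cir(S)\le12\tau\mu(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the subsets of $T$ of weight at least $\mu(T)/3$, let $S$ minimize
\[
                            \cir(S)+2\tau\mu(S).
\]
Comparison with $T$ gives $\cir(S)\le3\tau\mu(T)$.

Suppose $\mu(S)\ge2\mu(T)/3$. For $X\subseteq S$, let $Y$ be the lighter of
$X$ and $S\setminus X$. The set $S\setminus Y$ is admissible, so minimality
and \eqref{eq:local-global} give
\[
        2\tau\mu(Y)\le\cir(S\setminus Y)-\cir(S)\le2\cp(X,S\setminus X).
\]
Hence (a) holds. Otherwise $S$ and $T\setminus S$ both have weight at least
$\mu(T)/3$, and $\cir(T\setminus S)\le4\tau\mu(T)$ by
\eqref{eq:difference}. Hence (b) holds.
\end{proof}

Lemma~\ref{lem:poincare} says that the embedding is small on an expander
on average. After two cheap directed cuts, it is small at every remaining
vertex.

\begin{lemma}[Trimming]\label{lem:trim}
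Let $S$ be a $\tau$-expander, let $F:S\to\R^q$ have mean zero, and let
$0<\eta<1$. There are $X,Y\subseteq S$ with
\[
 \mu(X),\ \mu(Y)\le\eta\mu(S),\qquad
 \cp(X,S\setminus X),\ \cp(S\setminus Y,Y)\le\eta\tau\mu(S),
\]
such that every $v\in S\setminus(X\cup Y)$ satisfies
\begin{equation}\label{eq:pointwise}
                 \norm{F(v)}^2\le\frac{C\kappa\En_S(F)}{\eta\tau^2\mu(S)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $h=\norm F^2$ and $M=\sum_S\mu h$. Lemma~\ref{lem:variation}, with
$z_e=1$ and $b=\norm F$, gives $\TV_S(h)\le2\sqrt{M\En_S(F)}$. By
Lemma~\ref{lem:poincare},
\[
             \Theta:=\max\{\TV_S(h),\tau M\}\le C\kappa\En_S(F)/\tau.
\]
If $\Theta=0$, take $X=Y=\varnothing$. Otherwise put
$s=\Theta/(\eta\tau\mu(S))$. Take $r$ from Lemma~\ref{lem:potential}, and
let $m_\pm$ be medians of $p_\pm=r\pm h$. By \eqref{eq:median},
\begin{equation}\label{eq:deviation}
                \sum_S\mu\,|p_\pm-m_\pm|\le\Theta/\tau=\eta s\mu(S).
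\end{equation}
Since $D_S(p_\pm)\le\Theta$, there are thresholds
$t_+\in[m_++s,m_++2s]$ and $t_-\in[m_--2s,m_--s]$ at which the level cuts of
$p_+$ and $p_-$ have capacity at most $\Theta/s=\eta\tau\mu(S)$. Put
$X=\{p_+>t_+\}$ and $Y=\{p_-\le t_-\}$. The bounds on their weights follow
from \eqref{eq:deviation} and Markov's inequality.

Average the identity $m_+-m_-=2h-(p_+-m_+)+(p_--m_-)$ over $S$. Using
$M\le\eta s\mu(S)$ and \eqref{eq:deviation}, we get $m_+-m_-\le4s$.
Outside $X\cup Y$, therefore, $2h=p_+-p_-\le t_+-t_-\le8s$. This is
\eqref{eq:pointwise}.
\end{proof}

\section{Smooth partitioning of the embedding}\label{sec:geometry}

Lemma~\ref{lem:variation} needs functions whose slopes with respect to $F$
have bounded moments, so indicators of cells will not do. Smooth
localization of spectral embeddings appears in~\cite{LOT}, and partitions
with buffers appear in~\cite{MMSV}. We use correlated sampling
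\cite{KT,BHHRRS} of Gaussian measures, in the Poisson form of~\cite{LEG},
and record the margin by which each sample wins.

\begin{lemma}[Gaussian clocks]\label{lem:clocks}
Fix $t>0$ and a finite set of unit vectors in $\R^q$. There are random
labels $\iota(a)$ and random functions $\chi_i$ on this set, with values in
$[0,1]$, such that $\chi_i(a)=0$ unless $i=\iota(a)$, and
\begin{gather}
 \Prob[\chi_{\iota(a)}(a)<1]\le1/100,\qquad
 \Prob[\iota(a)=\iota(b)]\le e^{-t^2\norm{a-b}^2/8},   \label{eq:clocks}\\
 \sum_i|\chi_i(a)-\chi_i(b)|\le t\,z_{ab}\norm{a-b},     \label{eq:slope}
\end{gather}
where each $z_{ab}\ge2$ is subgaussian.
\end{lemma}

\begin{proof}
Let $(\xi_i,g_i)$ be the points of a Poisson process on
$(0,\infty)\times\R^q$ whose intensity is Lebesgue measure times
$\mathcal N(0,I)$. For a unit vector $a$, define the clocks
\[
                    \xi_i(a)=\xi_i\exp(-t\ip{g_i}a+t^2/2).
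\]
The function $\exp(t\ip ga-t^2/2)$ is the density of $\mathcal N(ta,I)$ with
respect to $\mathcal N(0,I)$. By the mapping theorem, the points
$(\xi_i(a),g_i-ta)$ again form a Poisson process with the original
intensity. In particular, the marks $g_i$ of the smallest and of the
second smallest clock at $a$ each have law $\mathcal N(ta,I)$, and the ratio
of these two clocks is uniform on $(0,1)$.

Let $\iota(a)$ be the index of the smallest clock, and put
\[
 \Gamma_i(a)=\max\Bigl\{0,\ \min_{j\ne i}\log\frac{\xi_j(a)}{\xi_i(a)}\Bigr\},
 \qquad \chi_i(a)=\min\{1,100\,\Gamma_i(a)\}.
\]
The margin $\Gamma_{\iota(a)}(a)$ is exponential with mean one, which gives
the first bound in \eqref{eq:clocks}. The pair $(g_{\iota(a)},g_{\iota(b)})$ is
a coupling of $\mathcal N(ta,I)$ and $\mathcal N(tb,I)$. The probability that
its entries agree is at most the integral of the minimum of the two
densities. The integral of their geometric mean is
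$e^{-t^2\norm{a-b}^2/8}$, which gives the second bound.

For \eqref{eq:slope}, assume $a\ne b$ and put $x=t\norm{a-b}$. Center the
marks of the two smallest clocks at $a$ and of the two smallest clocks at
$b$, and project them on the direction of $a-b$. This gives four standard
Gaussian variables. Let $Z$ be the sum of their absolute values. Put
$i=\iota(a)$, and let $j\ne i$ minimize $\xi_j(b)$. Then $j$ indexes one of
the two smallest clocks at $b$, and
\[
 \Gamma_i(a)-\Gamma_i(b)
  \le\log\frac{\xi_j(a)}{\xi_i(a)}-\log\frac{\xi_j(b)}{\xi_i(b)}
  =t\ip{g_i-g_j}{a-b}\le x^2+xZ.
\]
No other index has a larger margin at $a$ than at $b$. Exchanging $a$ and
$b$, we find that the left side of \eqref{eq:slope} is at most
$\min\{2,200(x^2+xZ)\}\le200(1+Z)x$. Take $z_{ab}=200(1+Z)$.
\end{proof}

\begin{lemma}[Partitioning the embedding]\label{lem:geometry}
Let $F$ satisfy \eqref{eq:isotropy} for an integer $\ell\ge1$. There are at
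least $2\ell/3$ functions $h$ with pairwise disjoint supports, each satisfying
\[
 0\le h\le\norm F^2,\qquad \sum_v\mu(v)h(v)\ge\frac1{16},\qquad
 \TV(h)\le C\sqrt{\kappa\En(F)\log(\ell+1)}.
\]
\end{lemma}

\begin{proof}
Put $\alpha(v)=\norm{F(v)}$ and $m_v=\mu(v)\alpha(v)^2$, and call $m_v$ the
mass of $v$. Apply Lemma~\ref{lem:clocks}, with $t^2=200\log(1600\ell)$, to
the vectors $a_v=F(v)/\alpha(v)$ for which $F(v)\ne0$. The labels divide
these vertices into cells. Put $h_i(v)=\alpha(v)^2\chi_i(a_v)$, with value
zero when $F(v)=0$. For an arc $e=uv$, let $z_e=z_{a_ua_v}$ if $a_u$ and $a_v$
are defined and distinct, and let $z_e=2$ otherwise. Define $R_v$ by
\eqref{eq:load}.

\paragraph{Mass of the cells.}
Call a cell light if its mass is at most $9/8$. Fix $v$ with $F(v)\ne0$.
By \eqref{eq:isotropy}, $\sum_um_u\ip{a_u}{a_v}^2\le1$. The vertices with
$\norm{a_u-a_v}\le1/5$ therefore have total mass at most
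$(50/49)^2\le17/16$. By \eqref{eq:clocks}, the other vertices in the cell of
$v$ have expected total mass at most $\ell e^{-t^2/200}=1/1600$. Markov's
inequality shows that this cell is light with probability at least
$99/100$. Together with the first bound in \eqref{eq:clocks}, this shows
that the nonnegative variable $\ell-\sum_{i\text{ light}}\sum_v\mu(v)h_i(v)$
has expectation at most $\ell/50$. Also, $\Ex\sum_vm_vR_v\le C\kappa\ell$ by
Lemma~\ref{lem:variation}. By Markov's inequality again, we can fix an
outcome for which
\begin{equation}\label{eq:outcome}
 \sum_{i\text{ light}}\sum_v\mu(v)h_i(v)\ge\frac{15\ell}{16},\qquad
 \sum_vm_vR_v\le C_1\kappa\ell,
\end{equation}
where $C_1$ is absolute.

Start with the functions of the light cells. As long as two functions have
$\sum\mu h<1/16$, replace them by their sum. At most one such function
remains, and we discard it. The other functions have
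$1/16\le\sum\mu h\le9/8$, and these sums total at least $7\ell/8$. There are
thus at least $7\ell/9$ functions. Their supports are disjoint, so by
\eqref{eq:outcome} at most $\ell/9$ of them violate
\begin{equation}\label{eq:good-load}
                        \sum_{v\in\supp h}m_vR_v\le9C_1\kappa.
\end{equation}
Discarding those leaves at least $2\ell/3$.

\paragraph{Variation.}
Let $h$ be one of the remaining functions. Suppose an arc $e$ has endpoints
$u,v$, named so that $h(u)>h(v)$. Then $u\in\supp h$. If $F(v)=0$, then
$|\nabla_eh|\le\alpha(u)\norm{\nabla_eF}$. Otherwise put
$\beta=\min\{\alpha(u),\alpha(v)\}$. The identity
\[
 \norm{\nabla_eF}^2=(\alpha(u)-\alpha(v))^2+\alpha(u)\alpha(v)\norm{a_u-a_v}^2
\]
gives $\beta\norm{a_u-a_v}\le\norm{\nabla_eF}$. By \eqref{eq:slope},
\[
 |\nabla_eh|\le\alpha(u)^2-\beta^2+\beta^2tz_e\norm{a_u-a_v}
            \le(2+tz_e)\,\alpha(u)\norm{\nabla_eF}.
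\]
Since $tz_e\ge2$, Lemma~\ref{lem:variation} applies with
$b=2t\alpha\one_{\supp h}$. With \eqref{eq:good-load}, it gives
$\TV(h)^2\le C\kappa t^2\En(F)$.
\end{proof}

\section{Adaptive selection of exactly \texorpdfstring{$k$}{k} sets}
\label{sec:selection}

Fix $k\ge2$ and any $\lambda>\lambda_k^*(G)$. Set
\begin{equation}\label{eq:constants}
            \tau=C_0\sqrt{\kappa\lambda k\log k},\qquad \eta_j=\frac1{8j^2},
\end{equation}
where $C_0$ is a large absolute constant. Note that $\sum_j\eta_j<1/4$.

\subsection{One round}

At the start of round $j\ge1$ we hold $\tau$-expanders $S_1,\ldots,S_p$ and
pairwise disjoint retained parts $K_i\subseteq S_i$. They satisfy the
following conditions, in which $H_j=\sum_{j'<j}\eta_{j'}$.
\begin{enumerate}
\item[(I1)] The deficit $\ell=k-p$ satisfies $1\le\ell\le(2/3)^{j-1}k$.
\item[(I2)] Each $S_i$ was selected in an earlier round, and sets selected
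            in the same round are disjoint.
\item[(I3)] $\mu(S_i\setminus K_i)\le2H_j\mu(S_i)$ and
            $\cir(K_i)\le(5+4H_j)\tau\mu(S_i)$.
\end{enumerate}
These hold for $j=1$ with $p=0$. For every $j$, condition (I3) implies that
$K_i$ is nonempty and
\begin{equation}\label{eq:retained}
                     \cir(K_i)\le6\tau\mu(S_i)\le12\tau\mu(K_i).
\end{equation}
Expanders from different rounds may overlap. Only the retained parts enter
the final family, and they need not be expanders.

\begin{lemma}\label{lem:round}
Suppose {\rm(I1)--(I3)} hold for $j$. One can shrink the sets $K_i$ so that
{\rm(I3)} holds for $j+1$, and then find at least $2\ell/3$ disjoint nonempty
sets $T\subseteq V\setminus\bigcup_iK_i$ with $\cir(T)\le\tau\mu(T)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:embedding} to $S_1,\ldots,S_p$, obtaining a map $F$.
By (I2) and \eqref{eq:superadditive},
\[
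                     \sum_i\En_{S_i}(F)\le(j-1)\En(F)\le2j\ell\lambda.
\]
Apply Lemma~\ref{lem:trim} to $F$ on each $S_i$ with $\eta=\eta_j$, and remove
the two resulting sets from $K_i$, one after the other. Restricting a
directed cut of $S_i$ to a subset does not increase its capacity. By
\eqref{eq:local-global}, each removal therefore increases $\cir(K_i)$ by at
most $2\eta_j\tau\mu(S_i)$. It decreases $\mu(K_i)$ by at most
$\eta_j\mu(S_i)$. This proves (I3) for $j+1$.

Let $M_i$ be the maximum of $\norm F^2$ on the new set $K_i$. By
\eqref{eq:pointwise} and \eqref{eq:constants},
\begin{equation}\label{eq:old-mass}
 \sum_iM_i\mu(S_i)\le\frac{C\kappa j\ell\lambda}{\eta_j\tau^2}
                  \le\frac{C}{C_0^2}\cdot\frac{j^3\ell}{k}\le\frac C{C_0^2}.
\end{equation}
The last step uses (I1) and the boundedness of $j^3(2/3)^{j-1}$.

Put $U=\bigcup_iK_i$. For each function $h$ given by Lemma~\ref{lem:geometry},
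let $h'=h\one_{U^c}$. Since $0\le h\le M_i$ on $K_i$, every arc satisfies
\[
               |\nabla_eh'|\le|\nabla_eh|+\sum_iM_i|\nabla_e\one_{K_i}|.
\]
Using \eqref{eq:retained} and \eqref{eq:old-mass}, we obtain
\begin{gather*}
 \TV(h')\le C\sqrt{\kappa\ell\lambda\log(\ell+1)}+12\tau\sum_iM_i\mu(S_i)
        \le C\tau\Bigl(\frac1{C_0}+\frac1{C_0^2}\Bigr),\\
 \sum_v\mu(v)h'(v)\ge\frac1{16}-\frac C{C_0^2}.
\end{gather*}
None of these constants depends on $j$, $k$, or $G$. Choose $C_0$ so that
$\TV(h')\le\tau/64$ and $\sum\mu h'\ge1/32$. Lemma~\ref{lem:rounding} gives a
nonempty set $T\subseteq\supp h'$ with $\rho(T)\le\tau/2$, and
Lemma~\ref{lem:easy} gives $\cir(T)\le\tau\mu(T)$. The sets obtained from
different functions are disjoint.
\end{proof}

\subsection{Completing the family}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:vertex}]
The lower bounds are in Lemma~\ref{lem:easy}. For the upper bounds, start
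with $j=1$. In round $j$, take the $n\ge2\ell/3$ sets supplied by
Lemma~\ref{lem:round}, and apply Lemma~\ref{lem:cut} to each. Suppose that $a$
of them yield an expander and that the other $n-a$ split in two.

If $a+2(n-a)<\ell$, then $a<\ell$ and $a>2n-\ell\ge\ell/3$. Add the $a$
expanders to the list, each with itself as its retained part. They are
disjoint from one another and from the old retained parts. The new deficit
lies between $1$ and $2\ell/3$, so (I1)--(I3) hold for $j+1$.

Since the deficit decreases, some round has $a+2(n-a)\ge\ell$. The sets
produced by Lemma~\ref{lem:cut} in that round, together with
$K_1,\ldots,K_p$, are at least $k$ disjoint nonempty sets. Each of them
satisfies $\cir(S)\le12\tau\mu(S)$, by Lemma~\ref{lem:cut} or
\eqref{eq:retained}. Applying Lemma~\ref{lem:rounding} to $\one_S$ gives a
nonempty subset of return conductance at most $24\tau$. Thus
\[
                  \rho_k(G)\le24C_0\sqrt{\kappa\lambda k\log k}.
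\]
Let $\lambda$ decrease to $\lambda_k^*(G)$.
\end{proof}

To compare Theorem~\ref{thm:vertex} with~\cite{KLT}, replace each edge of an
undirected graph by two opposite arcs. Symmetrizing a circulation preserves
\eqref{eq:rayleigh}, so the reweighted eigenvalues agree with those
of~\cite{KLT}. A vertex set $Z$ meeting every excursion from $S$ covers all
edges between $S$ and $S^c$. Hence $\partial^+(S\setminus Z)\subseteq Z$. If
$\rho(S)\le1/2$, the set $S\setminus Z$ for a lightest such $Z$ has vertex
expansion at most $2\rho(S)$. The $k$-way vertex expansion of~\cite{KLT},
which is truncated at one by definition, is therefore at most $2\rho_k(G)$.

\section{Sharpness of the dependence on \texorpdfstring{$k$}{k}}
\label{sec:sharpness}

This section is in the arc model.

\begin{proposition}\label{prop:sharpness}
For every integer $k\ge2$, some weighted directed graph $G$ satisfies
\[
              \rho_k(G)\ge\frac1C,\qquad \lambda_k^*(G)\le\frac C{k\log k}.
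\]
\end{proposition}

A directed cycle of length $k$ has $\rho_k=1/2$ and $\lambda_k^*\le1$. We may
therefore assume that $k$ exceeds a large absolute constant.

In our example, all cycles pass through bottleneck arcs of total weight
$O(1/k)$. Each of $k$ sets can use these arcs in full for its own excursions,
whereas a single circulation has to share them. This accounts for the factor
$k$. The logarithm comes from the expansion of small sets in Gaussian space.

Let $\nu$ be the standard Gaussian measure on $\R^q$. We use Borell's
theorem~\cite{Borell}: if $x,x'$ are jointly Gaussian with law $\nu$ and
cross-covariance $\gamma I$, where $0\le\gamma\le1$, then among measurable sets
$B$ of a given measure, half-spaces minimize $\Prob[x\in B,\ x'\notin B]$.
For $0<\delta\le1/32$, a \emph{$\delta$-pair} is such a pair $(x,y)$ with
\[
             \gamma=\sqrt{1-\sigma^2},\qquad \sigma=32\delta/\sqrt{\log k}.
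\]

\begin{lemma}\label{lem:gaussian}
If $(x,y)$ is a $\delta$-pair and $\nu(B)\le k^{-1/2}$, then every measurable
set $B'$ satisfies
\[
               2\Prob[x\in B,\ y\notin B']\ge(1+\delta)\nu(B)-\nu(B').
\]
\end{lemma}

\begin{proof}
The left side equals $\Prob[\one_B(x)\ne\one_{B'}(y)]+\nu(B)-\nu(B')$. Put
$p=\Prob[x\in B\mid y]$. Then
\[
 \Prob[\one_B(x)\ne\one_{B'}(y)]\ge\Ex\,p(1-p)=\Prob[x\in B,\ x'\notin B],
\]
where $x'$ is a conditionally independent copy of $x$ given $y$. The pair
$(x,x')$ has cross-covariance $(1-\sigma^2)I$. By Borell's theorem, it suffices
to bound the last probability for $B=\{x_1\ge b\}$, and
$b\ge\frac12\sqrt{\log k}$ because $k$ is large. Write
$x_1'=(1-\sigma^2)x_1+\sigma'z$, where $z$ is an independent standard Gaussian
variable and $\sigma'\ge\sigma$. If $b\le x_1\le b+\sigma$ and $z<-1$, then
$x_1'<b$. Since $\Prob[x_1>b+\sigma]\le e^{-b\sigma}\nu(B)$ and
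$\sigma\sqrt{\log k}\le1$, this event has probability at least
\[
 \tfrac18(1-e^{-b\sigma})\nu(B)\ge\tfrac1{32}\sigma\sqrt{\log k}\,\nu(B)
                                                  =\delta\nu(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharpness}]
Put $\theta=(33/32)^{1/5}$ and $J=\lceil\log k\rceil$, and let $N$ be the least
integer with $\theta^N\ge\log k$. A \emph{site} is a pair of integers $(i,j)$
with $|i|\le N$ and $|j|\le J$, and $i$ is its row. Set
\[
 n_j=224+|j|,\qquad c(i,j)=\theta^{-2|i|}n_j^{-2},\qquad
 \beta_i=\theta^{-|i|}/k.
\]
For large $k$, every site has $c(i,j)\ge k^{-1/2}$. Divide $\R$ into $M$
intervals of equal Gaussian measure, and let $\Omega$ be the resulting set of
boxes in $\R^q$. The integers $M$ and $q$ are chosen below.

\paragraph{The graph.}
Each site carries a copy of $\Omega$. There are also terminals $o$, $s_i$, and
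$t_i$, for $|i|\le N$. A \emph{$\delta$-link} from site $a$ to site $a'$ has, for
all $\omega,\omega'\in\Omega$, an arc from $(\omega,a)$ to $(\omega',a')$ of weight
\[
                 \max\{c(a),c(a')\}\,\Prob[x\in\omega,\ y\in\omega'],
\]
where $(x,y)$ is a $\delta$-pair. The graph has the following arcs.
\begin{enumerate}
\item A vertical link from $(i,j)$ to $(i+1,j)$, with $\delta=1/32$.
\item A horizontal link from $(i,j)$ to $(i,j+1)$, with
      $\delta=7/\min\{n_j,n_{j+1}\}$.
\item Arcs from $s_i$ to all vertices of $(i,-J)$, and from all vertices of
      $(i,J)$ to $t_i$. In addition, $s_{-N}$ sends an arc to every vertex of
      row $-N$, and every vertex of row $N$ sends an arc to $t_N$. An arc
      between a terminal and site $a$ has weight $c(a)/|\Omega|$.
\item Arcs $o\to s_i$ and $t_i\to o$, each of weight $\beta_i$.
\end{enumerate}
Every vertex $v$ of site $a$ has $c(a)\le|\Omega|\mu(v)\le Cc(a)$. The reflection
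$(i,j)\mapsto(-i,-j)$, which exchanges $s_i$ with $t_{-i}$ and fixes $o$,
reverses all arcs and preserves their weights.

\paragraph{The eigenvalue.}
Let $\zeta(\omega)\in\R^q$ be the Gaussian barycenter of the box $\omega$. For a
uniform box, its coordinates are independent and centered, with a common
variance of at most one. Choose $M$ so large that this variance is at least
$1/2$ and that, for each of the finitely many $\delta$-pairs used, a coordinate
of the difference of the two barycenters has mean square at most $3\sigma^2$.
This is possible because $\Ex(x_1-y_1)^2\le2\sigma^2$. Define
\[
               F(\omega,(i,j))=(1-|j|/J)\,\zeta(\omega),
\]
and let $F$ vanish at the terminals.

Choose an arc, with probability proportional to its weight, from one link or
from the arcs between one terminal and one site. Then $\norm{\nabla_eF}^2/q$ is
an average of $q$ independent copies of a bounded variable whose law does not
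depend on $q$. Denote its mean by $L_e$, and put $L_e=0$ for the arcs at $o$.
By the law of large numbers, we can choose $q\ge2k$ so that
\begin{equation}\label{eq:lln}
         \sum_ew_e\,\bigl|\norm{\nabla_eF}^2/q-L_e\bigr|\le\frac1{k\log k}.
\end{equation}
On a vertical link, $L_e\le C/\log k$. On a horizontal link leaving $(i,j)$,
$L_e\le C/(n_j^2\log k)+2/J^2$. Arcs at $s_{-N}$ or $t_N$ have $L_e\le1$, and all
other arcs at terminals have $L_e=0$.

Deleting $o$ makes the graph acyclic. Every directed cycle therefore has the form
$o\to s_i\to\cdots\to t_{i'}\to o$. It uses at most $|i|+|i'|$ vertical arcs and
at most one horizontal arc for each $j$. The sum of $L_e$ along it is at most
\[
          \frac{C(1+|i|+|i'|)}{\log k}+\one_{\{i=-N\}}+\one_{\{i'=N\}}.
\]
Decompose a circulation $A$ into cycles. Those through $s_i$, and those through
$t_i$, have total weight at most $\beta_i$. With \eqref{eq:lln}, this gives
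\[
 \frac1q\sum_eA_e\norm{\nabla_eF}^2
   \le\frac C{\log k}\sum_i(1+|i|)\beta_i+2\beta_N+\frac1{k\log k}
   \le\frac C{k\log k}.
\]
The left side is the average eigenvalue of the nonnegative quadratic form
$u\mapsto\sum_eA_e\ip u{\nabla_eF}^2$ on $\R^q$. This form is thus at most
$C\norm u^2/(k\log k)$ on a subspace of dimension at least $q/2\ge k$. The site
$(0,0)$ alone gives $\sum_v\mu(v)\ip u{F(v)}^2\ge c(0,0)\norm u^2/2$. Hence
$\lambda_k(A)\le C/(k\log k)$ for every $A$.

\paragraph{The return conductance.}
For a vertex set $X$, let $x_X(i,j)$ be the fraction of site $(i,j)$ that lies in
$X$, and put $m_X(i,j)=c(i,j)x_X(i,j)$. Consider any $k$ disjoint nonempty sets.
At least $k/2$ of them contain no terminal. Since
$\sum_{i,j}\theta^{|i|}n_j^{1/2}c(i,j)\le C$, one such set $S$ satisfies
\begin{equation}\label{eq:weighted}
                  \sum_{i,j}\theta^{|i|}n_j^{1/2}m_S(i,j)\le C/k.
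\end{equation}
Take $P,Q$ as in \eqref{eq:order}. If $o\in P$, put $X=S\cup Q$. If $o\in Q$,
let $X$ be the reflection of $P\cup S$ and replace $S$ by its reflection; this
preserves $\rho(S)$ and \eqref{eq:weighted}. In both cases,
\[
                 S\subseteq X,\qquad o\notin X,\qquad b:=w(X,X^c)\le\ret(S).
\]
Since $\mu(S)\le C\sum m_S(i,j)$, it is enough to prove
\begin{equation}\label{eq:goal}
                             \sum_{i,j}m_S(i,j)\le Cb.
\end{equation}

If $b\ge1/k$, this follows from \eqref{eq:weighted}. Otherwise let $r$ be the
largest integer in $[0,N]$ with $b<\beta_r$. For $|i|\le r$ we have $t_i\notin X$,
because the arc $t_i\to o$ has weight greater than $b$. In such a row, the
horizontal link leaving $(i,j)$ contributes at least
$k^{-1/2}(x_X(i,j)-x_X(i,j+1))$ to $b$. The arcs from $(i,J)$ to $t_i$ contribute
at least $k^{-1/2}x_X(i,J)$. Summing shows that $x_X(i,j)\le k^{1/2}b\le k^{-1/2}$.
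Lemma~\ref{lem:gaussian} thus applies to every link leaving a site with
$|i|\le r$.

Let $b_j$ be the contribution to $b$ of the horizontal link leaving $(r,j)$. Its
parameter satisfies $1+\delta\ge(1+1/n_j)^3$, and
$c(r,j)\le(1+1/n_j)^2c(r,j+1)$. The lemma gives
\[
                    (1+1/n_j)\,m_X(r,j)\le m_X(r,j+1)+2b_j.
\]
This also holds for $j=J$ if we put $m_X(r,J+1)=0$ and let $b_J$ count the arcs
from $(r,J)$ to $t_r$. Summing over $j$, we get
\begin{equation}\label{eq:horizontal}
                             \sum_jm_X(r,j)/n_j\le2b.
\end{equation}

Let $b_{ij}$ be the contribution of the vertical link leaving $(i,j)$. Here
$1+\delta=\theta^5$ and $c(i,j)\le\theta^2c(i+1,j)$, so the lemma gives
$m_X(i,j)\le\theta^{-3}m_X(i+1,j)+2b_{ij}$ for $-r\le i<r$. Iterating, we find for
$|i|\le r$ that
\begin{equation}\label{eq:vertical}
 m_S(i,j)\le m_X(i,j)\le\theta^{-3(r-i)}m_X(r,j)+e_{ij},\qquad
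 e_{ij}=2\sum_{i\le i'<r}\theta^{-3(i'-i)}b_{i'j}.
\end{equation}
Summing the geometric series gives $\sum_{i,j}e_{ij}\le Cb$.

If $r=N$, the arcs from row $N$ to $t_N$ give $\sum_jm_X(N,j)\le b$, and
\eqref{eq:goal} follows by summing \eqref{eq:vertical}. Suppose that $r<N$, so
that $b\ge\theta^{-r-1}/k$. By \eqref{eq:weighted}, the sites with
$\theta^{|i|}n_j^{1/2}>\theta^r$ contribute at most $C\theta^{-r}/k\le Cb$ to
\eqref{eq:goal}. Every other site has $|i|\le r$ and $n_j\le\theta^{2(r-i)}$.
For such a site, \eqref{eq:vertical} gives
\[
                  m_S(i,j)\le\theta^{-(r-i)}m_X(r,j)/n_j+e_{ij}.
\]
By \eqref{eq:horizontal}, these terms also sum to at most $Cb$. This proves
\eqref{eq:goal}, so $\rho(S)\ge1/C$.
\end{proof}

\end{document}
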